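# Teichmüller discs that are holomorphic retracts: the Gekhtman–Marković conjecture in genus 0 and in genus at least 5

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

Let $\mathcal T=\mathcal T_{g,n}$ be Teichmüller space. A nonzero quadratic differential $q$, with at most simple poles at the marked points, generates a Teichmüller disc $\tau_q:\mathbb H\to\mathcal T$. A *retraction* for $q$ is a holomorphic map $F:\mathcal T\to\mathbb H$ with $F\circ\tau_q=\mathrm{id}$. Call $q$ *Carathéodory* if it has a retraction. Equivalently, the Carathéodory and Teichmüller metrics agree on its disc.

**Conjecture** (Gekhtman–Marković [GM]). *A differential is Carathéodory if and only if all its zeros at unmarked points have even order.*

**Previous results.**

- The "if" direction is due to Kra [K]; see [GM] for this formulation.
- Marković [Mar] proved that non-Carathéodory differentials exist on closed surfaces of every genus $g\ge2$.
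- Gekhtman and Marković proved the conjecture for $\mathcal T_{0,5}\cong\mathcal T_{1,2}$.
- A preprint of Lin and Su [LS] proves it for $\mathcal T_{0,6}\cong\mathcal T_{2,0}$.
- Apisa and Wright [AW1] classified a family of orbit closures that arises in this problem.

I know of no Teichmüller space of dimension greater than three for which the conjecture had been proved. The literature is quoted from memory.

**Theorem.** *The conjecture holds for $\mathcal T_{g,n}$, for every $n$, if $g=0$ or $g\ge5$.*

In particular, it holds for all closed surfaces of genus at least five. I do not settle the remaining cases with $1\le g\le4$. Section 8 shows where the method stops.

**Method.** Avila, Eskin and Möller [AEM] study an analytic object over an $SL(2,\mathbb R)$-invariant locus in two steps. First, they renormalise its Taylor expansion by the Teichmüller flow, which kills the coefficients in expanding Lyapunov directions. Second, they carry the resulting linear formula around a small loop and find an impossible unipotent monodromy.

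We apply both steps to a retraction (Propositions 3 and 5). Retractions are not canonical, so we replace equivariance by a positivity property and Fatou's theorem. In our loop, two singular points of odd order circle each other. The logarithm this produces generalises the failure of smoothness that Marković found in $\mathcal T_{0,5}$.

## 2. Notation and quoted results

The *singular set* $\Sigma$ of $(X,q)$ consists of the zeros and the marked points. A point $x$ of order $m$ has cone angle $k_x\pi$, where $k_x=m+2$. It is *odd* if $m$ is odd. The number of odd points is even. A *bad zero* is an unmarked odd zero.

Strata record which singular points are marked. We label the singular points and pass to finite covers of strata when convenient.

Suppose $q$ is not a square. Let $(\hat X,\omega)$ be its orientation double cover, with involution $J$, and put
$$H=H^1(\hat X,\hat\Sigma;\mathbb R)^-,\qquad p:H\to H^1(\hat X;\mathbb R)^-,\qquad \langle u,v\rangle=\tfrac12\int_{\hat X} p(u)\wedge p(v).$$
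The class $\omega=a+ib\in H\otimes\mathbb C$ is a holomorphic local coordinate on the stratum, and $\langle a,b\rangle$ is the area. We write $q+v$ for the differential with periods $\omega+v$, and regard functions on $\mathcal T$ as functions of differentials. The point $\tau_q(\lambda)$ underlies $a+\lambda b$.

Let $\gamma\subset X\setminus\Sigma$ be a closed curve with a closed lift $\gamma'$. Write $v(\gamma)=v(\gamma')$. Let $\gamma^*\in H$ be dual to $\gamma'-J\gamma'$, with the sign for which $\langle v,\gamma^*\rangle=v(\gamma)$. If $\gamma$ is the core of a cylinder, then $q+\zeta\gamma^*$ shears and stretches that cylinder. If $q$ is horizontally periodic, with cores $\gamma_j$ and heights $h_j$, then $b=\sum h_j\gamma_j^*$.

A *full locus of covers* of a stratum component $\mathcal N$ is obtained by pulling back a surface of $\mathcal N$ and following all its deformations in $\mathcal N$. Branch values and images of marked points must be singular points of the base. A *hyperelliptic component* is a stratum component that is a full locus of double covers of a genus zero stratum.

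We use the following published results.

**(Q1)** [EM, EMM] A closed $GL^+(2,\mathbb R)$-invariant subset of a stratum is a finite union of *invariant subvarieties*. Each is a properly immersed connected manifold $\mathcal M$, locally equal to $T\otimes\mathbb C$ for a real subspace $T\subset H$. Its area-one locus carries an $SL(2,\mathbb R)$-invariant probability measure of Lebesgue class, ergodic for the Teichmüller flow. The *rank* of $\mathcal M$ is $\frac12\dim p(T)$, an integer by [AEM].

**(Q2)** [SW] Every horocycle orbit closure in a stratum contains a horizontally periodic surface.

**(Q3)** [KMS, Mas] In almost every direction, the foliation of $q$ is uniquely ergodic and has no saddle connections. If $q,q'$ have the same area and the same horizontal measured foliation, and it has these two properties, then $\operatorname{dist}(\tau_q(iy),\tau_{q'}(iy))\to0$ as $y\to\infty$.

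**(Q4)** [GM] If $q$ is Carathéodory and horizontally periodic, with circumferences $w_j$, then it has a retraction satisfying
$$F\Big(a+\sum z_j\gamma_j^*\Big)=\frac{\sum w_jz_j}{\operatorname{area}(q)}\qquad(z_j\in\mathbb H).$$
In particular, all these differentials are Carathéodory.

**(Q5)** [EKZ, AMY] Put $\kappa(k)=(k^2-4)/(24k)$. Put $\eta(k)=1/(4k)$ for odd $k$, and $\eta(k)=0$ for even $k$. Let $\Lambda^\pm(\mathcal M)$ be the sum of the positive Lyapunov exponents on $H^1(\hat X)^\pm$. Then
$$\Lambda^+=\sum_x\kappa(k_x)+c(\mathcal M),\qquad \Lambda^-=\Lambda^++\sum_x\eta(k_x).$$
Here $3c(\mathcal M)L^2/\pi$ is the average, over area-one surfaces in $\mathcal M$, of the sum of the areas of the cylinders of circumference at most $L$.

**(Q6)** [AW1] An invariant subvariety of abelian differentials, with marked points allowed, is *geminal* if every cylinder can be deformed within it, either alone or equally with a twin. A twin is a parallel cylinder that is isometric to it on all nearby surfaces of the subvariety. A geminal subvariety of rank at least two is a full locus of covers of a stratum component $\mathcal N$, where one of the following holds:

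1. $\mathcal N$ consists of abelian differentials and the degree is at most two;
2. the covers are the orientation double covers;
3. $\mathcal N$ has genus zero.

**(Q7)** A translation surface that is not a torus cover has a smallest half-translation quotient, and the map to it factors through every other such quotient ([AW2], extending a theorem of Möller). A generic surface in a stratum component of rank at least two has no nontrivial quotient, apart from the hyperelliptic quotient in a hyperelliptic component [L1, AW3].

**(Q8)** [L2] For $g\ge5$, every stratum of non-square differentials with unlabelled singular points has exactly one non-hyperelliptic component.

## 3. The Taylor expansion of a retraction

Let $\mathcal C$ be the set of Carathéodory differentials. It is invariant under the mapping class group and closed by Montel's theorem. It is also $GL^+(2,\mathbb R)$-invariant: composing a retraction for $q$ with a suitable Möbius map gives one for $Aq$.

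Put $H_0=\{e\in H:\langle a,e\rangle=\langle b,e\rangle=0\}$. This space is constant along $GL^+(2,\mathbb R)$-orbits.

**Lemma 1.** *Let $q$ have area one and let $F$ be a retraction for $q$. There is a complex-valued quadratic form $S$ on $H_0$ such that*
$$F(q+\zeta e)=i+S(e)\zeta^2+O(\zeta^3).$$
*It has the following properties.*

*(a) $\operatorname{Im}S(e)\ge0$.*

*(b) If $A\in SL(2,\mathbb R)$ and $Aq$ lies over $\tau_q(\lambda)$, the form $S_\lambda$ of $Aq$ and its induced retraction depends only on $\lambda$, and is holomorphic in $\lambda$.*

*(c) If $S(e)=0$, then $q+te\in\mathcal C$ for all small real $t$.*

*Proof.* Let $f(\zeta)$ be the value of $(F-i)/(F+i)$ at $q+\zeta e$. Normalise distances so that Teichmüller discs have curvature $-1$.

Suppose first that the horizontal foliation is as in (Q3). For small real $t$, the differential $q'=q+te$ has the same area and horizontal foliation as $q$. By the Schwarz lemma and (Q3),
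$$\log\frac{y}{\operatorname{Im}F(q')}\le \operatorname{dist}(F(q'),iy)\le\operatorname{dist}(\tau_{q'}(i),\tau_q(iy))\le\log y+o(1).$$
Hence $\operatorname{Im}F(q')\ge1$, and so $\operatorname{Re}f(t)\ge0$.

The class $a+\lambda b$ is proportional to $\omega-\frac{\lambda-i}{\lambda+i}\bar\omega$. So replacing $\omega$ by $\mathrm e^{-i\theta}\omega$ replaces $f(\zeta)$ by $\mathrm e^{-2i\theta}f(\mathrm e^{i\theta}\zeta)$. The previous paragraph applies for almost every $\theta$, with a range of $t$ independent of $\theta$. By continuity,
$$\operatorname{Re}\big(f(\zeta)/\zeta^2\big)\ge0$$
on a punctured disc.

A holomorphic function with nonnegative real part extends over a puncture, and it vanishes identically if it vanishes there. Here the value at $0$ is $S(e)/2i$. This proves the expansion, part (a), the invariance of $S$ under rotations, and the implication
$$S(e)=0\ \Longrightarrow\ F(q+\zeta e)\equiv i.\tag{1}$$

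For $\lambda=x+iy$, the area-one differential $y^{-1/2}(a+\lambda b)$ has retraction $(F-x)/y$. Its expansion reads
$$F(a+\lambda b+\zeta e)=\lambda+S_\lambda(e)\zeta^2+O(\zeta^3).$$
The left side is holomorphic in $(\lambda,\zeta)$, which gives (b).

If $S(e)=0$, then (a) and the open mapping theorem give $S_\lambda(e)=0$ for all $\lambda$. By (1), $F(a+te+\lambda b)=\lambda$ for $(\lambda,t)$ near $(i,0)$. Thus $F$ is a retraction for $q+te$. ∎

The lemma shows that $dF$ vanishes on $H_0$. The identity $F\circ\tau_q=\mathrm{id}$ gives $dF(b)=1$ and $dF(a)=-i$. Therefore every retraction for $q$, of any area, satisfies
$$dF_q(v)=\langle\omega,v\rangle/\operatorname{area}(q).\tag{2}$$

## 4. Invariant subvarieties in $\mathcal C$

Suppose that a stratum $\mathcal Q$ with a bad zero meets $\mathcal C$. Using (Q1), **fix an invariant subvariety $\mathcal M\subset\mathcal C\cap\mathcal Q$ of largest dimension.** To prove the Theorem we must reach a contradiction when $g=0$ or $g\ge5$.

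Call an invariant subvariety *free* if $\gamma^*\in T$ for every cylinder core $\gamma$ on each of its surfaces. Stratum components are free. As I recall, the link between (Q4) and this condition was observed by Marković and is discussed in [AW1].

**Proposition 2.** *$\mathcal M$ is free.*

*Proof.* Rotate so that the given cylinder is horizontal. The horocycle flow preserves its height and circumference, so it persists on limits of the orbit. Since $T$ is locally constant, (Q2) lets us assume that $q$ is horizontally periodic.

For small $v\in T$, the surface $q+v$ is horizontally periodic and lies in $\mathcal C$. By (Q4), $q+v+t\gamma^*\in\mathcal C$ for small real $t$. Near $q$, the set $\mathcal C\cap\mathcal Q$ is a finite union of linear pieces $T'\otimes\mathbb C$ with $\dim T'\le\dim T$. One of these $T'$ must contain $T+\mathbb R\gamma^*$. Hence $\gamma^*\in T$. ∎

**Proposition 3.** *Almost everywhere on $\mathcal M$, every Oseledets subspace of $H$ with positive exponent lies in $T$. Consequently, $\Lambda^-(\mathcal M)$ is the sum of the positive exponents on $p(T)$.*

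*Proof.* Since $a,b\in T$, it suffices to consider an Oseledets subspace $E\subset H_0$ with positive exponent. Suppose the claim fails. By Lusin's theorem, there is a compact set $K$ of positive measure on which $E$ is continuous and $E\not\subset T$. We may also assume that $\mathcal C\cap\mathcal Q$ is a single branch of $\mathcal M$ near each point of $K$, since the other linear pieces meet that branch in measure zero.

By Fubini's theorem and ergodicity, there is a $q$ such that almost every rotation of $q$ is Oseledets regular and visits $K$ at arbitrarily large times. Fix a retraction for $q$.

For each $e\in H_0$, the function $\lambda\mapsto S_\lambda(e)$ is holomorphic with nonnegative imaginary part. By Fatou's theorem it is bounded along almost every geodesic ray from $i$. By polarisation, the same holds for the form $S_\lambda$ on the fixed space $H_0(q)$. Choose a ray with this property and the two properties above.

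Let $q_j\in K$ be visits along this ray, at parameters $\lambda_j$ leaving every compact set, and let $F_j$ be the induced retractions. After applying mapping classes and passing to a subsequence, $q_j\to q'\in K$ and $F_j\to F'$, where $F'$ is a retraction for $q'$. Let $S'$ be its quadratic form.

Given $e'\in E(q')$, choose $e_j\in E(q_j)$ converging to $e'$. Let $\tilde e_j\in H_0(q)$ be the parallel transport of $e_j$ back along the ray. The exponent is positive, so $\tilde e_j\to0$. Thus
$$S'(e')=\lim_j S_{\lambda_j}(\tilde e_j)=0.$$
By Lemma 1(c), $q'+te'\in\mathcal C$ for small $t$, so $e'\in T$. Hence $E(q')\subset T$, contrary to the choice of $K$. ∎

**Lemma 4.** *Let $D$ be a horizontal cylinder on a horizontally periodic surface in a free invariant subvariety. The subvariety contains a surface made of one horizontal cylinder, whose core separates if and only if that of $D$ does.*

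*Proof.* Shear the surface $q$ so that it has no vertical saddle connection. Then every vertical separatrix is dense. Multiply the heights of all cylinders other than $D$ by $t\in(0,1]$. By freeness, the resulting surfaces $q_t$ lie in the subvariety.

Suppose they have arbitrarily short saddle connections as $t\to0$. These are not horizontal and do not enter $D$. So they come from saddle connections on $q$ that miss $D$ and have horizontal components tending to zero. None is vertical, so their lengths on $q$ tend to infinity. They accumulate on a vertical separatrix missing $D$, which is impossible.

Thus $q_t$ has a limit point in the stratum. The cylinder $D$ persists there and has full area. ∎

## 5. The monodromy obstruction

Consider tuples $(Y,x_1,\dots,x_l,\psi)$ with $\operatorname{div}\psi=\sum m_jx_j$, where the points may coincide. We need a standard deformation fact (see [S]).

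**(D)** *Near a tuple for which $\psi$ is not a square, these tuples form a manifold. The relative positions of the points within each cluster of coincident points are part of a coordinate system.*

Indeed, $\sum m_jx_j\sim2K_Y$ is an equation in the Jacobian. Reglue a disc away from the $x_j$, with flat coordinate $u$, along a vector field $\xi\,\partial_u$. The equation changes by the cocycle $\pm2\xi'$. A holomorphic one-form annihilating all these cocycles is a constant multiple of $du$, and is therefore zero because $\psi$ is not a square. So the equation is a submersion even when the relative positions are fixed. This proves (D).

Let $m_1,m_2$ be odd with $m_1+m_2\ge0$. A *collision family* is a small neighbourhood $W$ of a tuple such that:

- $x_1=x_2$, and no other points coincide;
- the differential $\psi_0$ is not a square and consists of one horizontal cylinder.

By (D), $W_0=\{x_1=x_2\}$ is the zero set of a coordinate $\varepsilon=u(x_2)-u(x_1)$, where $u$ is a local coordinate on the surface.

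Suppose $x_1,x_2$ can be merged in a stratum component, with a non-square limit and no other collision. Then the component contains $W\setminus W_0$ for some collision family. To see this, note that by (D) every point of the merged stratum component is such a limit. By (Q2) and Lemma 4, one of these points has a single cylinder.

**Proposition 5.** *Let $W$ be a collision family. For $w\in W\setminus W_0$, let $q_w$ be $\psi_w$, or its pullback under a continuously varying cover. Assume that all branching and all marked points lie over the $x_j$. Suppose the underlying marked Riemann surfaces extend to a holomorphic map $W\to\mathcal T$, possibly after replacing $\varepsilon$ by a root. Then some $q_w$ is not Carathéodory.*

*Proof.* We use the period coordinates of $\psi_w$. Pullback is linear in periods, multiplies the pairing by the degree, and sends classes of horizontal cylinders to sums of such classes. So (Q4) and (2) apply in these coordinates in both cases.

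*Step 1: periods near the collision.* Let $I$ be the short segment from $x_1$ to $x_2$, and let $z$ be its period. Taking $u(x_1)=0$, we have $\psi_w=u^{m_1}(u-\varepsilon)^{m_2}\,du^2$ times a nonvanishing holomorphic function. The substitution $u=\varepsilon t$ shows that $z$ is $\varepsilon^N$ times a nonvanishing holomorphic function, where $N=(m_1+m_2+2)/2$. Change $\varepsilon$ so that $z=\varepsilon^N$.

Let $\Delta$ be a fixed small disc containing $I$, and put $\delta=(\partial\Delta)^*$. With a suitable choice of lift,
$$\langle\omega,\delta\rangle=\omega(\partial\Delta)=2z,\qquad\delta(I)=0.\tag{3}$$
A turn of $\varepsilon$ around $0$ acts by the Dehn twist about $\partial\Delta$. So the periods have the unipotent monodromy $\omega\mapsto\omega\pm2z\delta$.

Collapsing $I$ identifies the period space of $\psi_0$ with $H_I=\{v\in H:v(I)=0\}$. Let $y_0\in H_I\otimes\mathbb C$ be the periods of $\psi_0$. Let $\gamma$ and $h$ be the core and height of its cylinder, so that $\operatorname{Im}y_0=h\gamma^*$. Since $y_0(I)=0$ and $y_0(\gamma)\ne0$, there is a rational $e\in H$ with $e(I)=1$ and $e(\gamma)=0$.

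For a suitable constant $\mu\neq0$, the equation
$$\omega=y+\varepsilon^Ne+\mu\,\varepsilon^N(\log\varepsilon)\,\delta\tag{4}$$
defines a single-valued holomorphic map $y:W\setminus W_0\to H_I\otimes\mathbb C$. As $\varepsilon\to0$ with bounded argument, periods of arcs converge to those of the limit differential. So $y$ extends holomorphically to $W$ and restricts to period coordinates on $W_0$. Therefore $(\varepsilon,y)$ are coordinates on $W$, which we shrink to a polydisc. Replacing $\varepsilon$ by a root changes only $N$ and $\mu$.

*Step 2: a curve on which a retraction is linear.* Consider the curve
$$w(\varepsilon)=\big(\varepsilon,\ y_0-\mu\varepsilon^N(\log\varepsilon)\,\delta\big)$$
for small $\varepsilon$ in a sector around a ray on which $z\in i\mathbb R_{>0}$. It tends to $\psi_0$, and by (4) its periods are $y_0+ze$.

Choose a point $w_1$ on it with $z=it$, where $t/h$ is small, positive and rational. The imaginary periods $h\gamma^*+te$ are commensurable, so this surface is horizontally periodic. The cylinder with core $\gamma$ persists, and it is horizontal because $e(\gamma)=0$. Thus $\gamma^*$ and $h\gamma^*+te$ both lie in the span of the horizontal cylinder classes. Hence so does $e$.

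Suppose $q_{w_1}$ is Carathéodory. By (Q4) it has a retraction $F$ such that, for constants $c_0,c_1$,
$$F(w(\varepsilon))=c_0+c_1\varepsilon^N$$
near $w_1$. By analytic continuation, this holds on the whole sector.

*Step 3: the contradiction.* By hypothesis, $F$ is holomorphic on all of $W$. So
$$G(\varepsilon,s)=F(\varepsilon,y_0+s\delta)-c_0-c_1\varepsilon^N$$
is holomorphic on a bidisc and vanishes along $s=-\mu\varepsilon^N\log\varepsilon$.

If $G\not\equiv0$, let $\nu$ be the least value of $j+Nk$ among its monomials $\varepsilon^js^k$. Then
$$G(\varepsilon,-\mu\varepsilon^N\log\varepsilon)=\varepsilon^\nu\big(P(\log\varepsilon)+o(1)\big)$$
for a nonzero polynomial $P$. This is nonzero for small $\varepsilon$, which is impossible. Hence $G\equiv0$.

It follows that $dF(\delta)=0$ at $w_1$. But (2) and (3) show that $dF(\delta)$ is a nonzero multiple of $z=it$, a contradiction. ∎

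**Corollary 6.** *Suppose that in a stratum component a bad zero can be merged with another odd point, with a non-square limit and no other collision. Then the component is not contained in $\mathcal C$.*

*Proof.* The bad zero is unmarked, so the marked points stay distinct throughout the collision family. Apply Proposition 5. ∎

## 6. Proof of the Theorem in genus zero

A genus zero stratum is connected, and its singular points can be placed arbitrarily. By Corollary 6, it suffices to show that $\mathcal M=\mathcal Q$.

By (Q2) and Lemma 4, $\mathcal M$ contains a one-cylinder surface, with core $\gamma$. Its top and bottom boundaries are glued to form two trees, whose leaves are poles. Modulo $\gamma^*\in T$, the space $H$ consists of the variations of edge lengths that have equal totals on the two trees. Write $[\alpha]$ for the unit variation of an edge $\alpha$.

Choose a top edge $\alpha$ and a bottom edge $\beta$, each ending at a pole. Shear until these poles are vertically aligned. Nearby vertical leaves then close up, crossing $\alpha$ and $\beta$ once each. Freeness gives $[\alpha]+[\beta]\in T/\mathbb R\gamma^*$.

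We may therefore lengthen $\alpha$ and $\beta$ equally, by any amount, within $\mathcal M$. Make them much longer than all other edges together.

Let $\alpha'$ be another top edge. Its two sides lie in the short arc of the top boundary complementary to the two sides of $\alpha$. Shear until the pole of $\beta$ lies below the point of that arc midway between the two sides of $\alpha'$. The vertical leaves through $\alpha'$ now close up, crossing only $\alpha'$ and $\beta$, once each. Hence $[\alpha']+[\beta]\in T/\mathbb R\gamma^*$.

Likewise $[\alpha]+[\beta']\in T/\mathbb R\gamma^*$ for every bottom edge $\beta'$. These vectors span $H/\mathbb R\gamma^*$. So $T=H$ and $\mathcal M=\mathcal Q$. ∎

## 7. Proof of the Theorem in genus at least five

### 7.1. Rank one

**Lemma 7.** *If $\mathcal M$ has rank one, then $g\le4$.*

*Proof.* Here $p(T)$ is spanned by $p(a)$ and $p(b)$. The first three steps show that there are at least four odd points.

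*Step 1: every cylinder in a periodic direction separates.* Otherwise Lemma 4 gives a one-cylinder surface with an edge $\alpha$ on both its top and its bottom. The segment joining the two copies of the midpoint of $\alpha$ is a cylinder core $\gamma_1$. By freeness, $p(\gamma_1^*)=r\,p(a)+r'p(b)$. Here $r\neq0$, because $\gamma_1$ crosses the horizontal core once.

Orient the graph of horizontal saddle connections on $\hat X$ by $\omega$. The class $\gamma_1^*$ is nonzero on every directed cycle, so every such cycle contains one of the two lifts of $\alpha$.

In-degrees equal out-degrees, so the graph is a union of edge-disjoint simple directed cycles. There can be at most two of these. But an odd zero lifts to a vertex with at least three outgoing edges, a contradiction.

*Step 2: a pillowcase cover.* The plane $p(T)$ is spanned by the classes of two nonparallel cylinders, so it is rational. Hence the absolute periods of $\omega$ form a lattice $L$.

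Integration from a fixed point of $J$ gives a map $\hat\pi:\hat X\to E=\mathbb C/L$, of some degree $d$, which is surjective on integral first homology. It descends to a degree $d$ map $\pi$ from $X$ to the pillowcase $E/\pm1$.

Take a closed geodesic of $E$ avoiding $\hat\pi(\hat\Sigma)$ and the 2-torsion points, and let $\gamma'$ be a component of its preimage. By Step 1, $\gamma'+J\gamma'$ is null-homologous. By freeness, the Poincaré dual of $\gamma'$ therefore lies in $p(T)=\hat\pi^*H^1(E;\mathbb R)$.

Since $\hat\pi_*$ is surjective, this dual is the pullback of an integral class. So $\hat\pi_*\gamma'$ is divisible by $d$, and $\gamma'$ is the whole preimage. Thus every closed geodesic of the pillowcase avoiding $\pi(\Sigma)$ has connected preimage in $X$.

*Step 3: $d$ is odd.* Suppose $x\in\Sigma$ does not lie over a corner of the pillowcase. Then $\pi(x)$ lies on a closed geodesic. Nearby parallel geodesics on its two sides lift to cores $\gamma_1,\gamma_2$. The class $\gamma_1^*-\gamma_2^*$ lies in $T\cap\ker p$, and deforming along it moves $\pi(x)$.

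Join three corners pairwise by saddle connections of the pillowcase. After a generic small deformation in $(T\cap\ker p)\otimes\mathbb C$, no point of $\pi(\Sigma)$ lies in their interiors. By Step 2, the monodromy around each of these three segments is a $d$-cycle.

So the signs of the local monodromies at the three corners have all pairwise products equal to $(-1)^{d-1}$. Multiplying the three relations shows that $d$ is odd. Each of the four corners therefore has a preimage of odd local degree, which is an odd point.

*Step 4: the genus bound.* We have $24(\kappa+\eta)(k)\ge k-2$ for even $k$, and $24(\kappa+\eta)(k)>k$ for odd $k$. Also $\sum(k_x-2)=4g-4$. Proposition 3 gives $\Lambda^-=1$, so (Q5) yields
$$24>(4g-4)+8.$$
Hence $g\le4$. ∎

### 7.2. Higher rank

**Lemma 8.** *If $\mathcal M$ has rank at least two, it is a stratum component or a full locus of covers of a genus zero stratum.*

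*Proof.* Mark $\hat\Sigma$ on the double covers. Each cylinder lifts to a pair of twins, so by Proposition 2 the locus of double covers is geminal. For a generic surface, let $\hat X\to Y\in\mathcal N$ be given by (Q6). Since the rank is at least two, $\hat X$ is not a torus cover. Let $Z$ be its smallest quotient, given by (Q7). Both $X$ and $Y$ cover $Z$.

By (Q7), either $Y=Z$, or $\mathcal N$ is hyperelliptic and $Z$ is the hyperelliptic quotient. Mark on $Z$ the branch values of $Y\to Z$ and the images of the singular points of $Y$. In both cases, deformations of $Y$ in $\mathcal N$ correspond to arbitrary deformations of $Z$ in its stratum. So $X\to Z$ exhibits $\mathcal M$ as a full locus of covers.

If $Z$ has genus zero, we are done. Otherwise $Y=Z$, and case 3 of (Q6) is excluded. Case 1 is excluded because $q$ is not a square. In case 2 the map $\hat X\to Z$ has degree two, so $X=Z$ and $\mathcal M$ is a stratum component. ∎

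In the next two lemmas, $\mathcal M$ has rank at least two and is a full locus of degree $d\ge2$ covers $X\to Y$ of a genus zero stratum $\mathcal N$. Let $B$ be the singular set of $Y$. Because of the rank, $Y$ is not a pillowcase. So it has a zero and at least five poles.

**Lemma 9.** *If $d$ is odd, then $g\le4$.*

*Proof.* Proposition 3 gives $\Lambda^-(\mathcal M)=\Lambda^-(\mathcal N)$. Since $\Lambda^+(\mathcal N)=0$, (Q5) gives
$$\Lambda^-(\mathcal N)=\sum_{y\in B}\eta(k_y),\qquad c(\mathcal N)=-\sum_{y\in B}\kappa(k_y).$$
With both areas normalised to one, a closed geodesic of length at most $L$ lifts to closed geodesics of length at most $\sqrt d\,L$. Hence $c(\mathcal M)\ge c(\mathcal N)/d$. Applying (Q5) to $\mathcal M$, we get
$$\sum_x(\kappa+\eta)(k_x)\le\sum_{y\in B}\Big(\eta(k_y)+\frac{\kappa(k_y)}d\Big),\tag{5}$$
where $x$ runs over all preimages of $B$.

Put
$$\varphi(k)=72(\kappa+\eta)(k)-(k-2)=\begin{cases}2k+2+6/k,&k\text{ odd},\\ 2k+2-12/k,&k\text{ even}.\end{cases}$$
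For $y\in B$ with $k=k_y$, put
$$R_y=\sum_{x\mapsto y}\varphi(k_x)-72\eta(k)-\frac{3(k^2-4)}{kd}-\Big(8-\frac9d\Big)(k-2).$$
Since $\sum(k_x-2)=4g-4$ and $\sum(k_y-2)=-4$, inequality (5) becomes
$$4g-4+\sum_yR_y\le32-\frac{36}d.\tag{6}$$

We have $\varphi\ge0$, and $\varphi\ge10$ on odd integers. Also $\varphi(4)=7$, and $\varphi(j)\ge2j$ for every other $j\ge3$. The numbers $k_x$ over $y$ are multiples of $k$ with sum $k d$. There are four cases.

- If $k=1$, some $k_x$ is odd because $d$ is odd. So $R_y=\sum\varphi(k_x)-10\ge0$.
- If $k=2$, then $R_y=\sum\varphi(k_x)\ge0$.
- If $k=4$, then $R_y\ge7d-16+9/d>6d-14$.
- If $k\ge3$ and $k\ne4$, then, since $2d-8+6/d\ge0$,
$$R_y>k\Big(2d-8+\frac6d\Big)+10-\frac{18}d\ge6d-14.$$

As $Y$ has a zero and $d\ge3$, inequality (6) gives
$$4g-4<46-6d-\frac{36}{d}\le16.$$
Hence $g\le4$. ∎

Call a pole of $Y$ *smooth* if all its preimages are unmarked regular points. Its monodromy is then a fixed-point-free involution.

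**Lemma 10.** *If $d$ is even, then $d=2$ and $Y$ has a smooth pole.*

*Proof.* Take a simple arc joining two poles, with interior disjoint from $B$. We can deform $Y$ in $\mathcal N$ so that this arc becomes one boundary of a cylinder $D$, with a zero on the other boundary and no regular point of $B$ in $\bar D$.

To see this, first ignore the regular points of $B$. Take a differential on the sphere in which the two poles are replaced by a double pole. Truncate its half-infinite cylinder and fold the boundary into a segment. Perturb so that the cylinder does not fill the surface, and put the regular points outside its closure. This realises one arc with the given endpoints. It realises all of them, because the pure mapping class group is transitive on such arcs and the stratum is connected over $\mathcal T_{0,|B|}$.

Every annulus over $D$ has a zero on its far boundary. So each cylinder of $X$ over $D$ consists of one such annulus, or of two joined along a nonsingular preimage of the arc. The ratios of the heights of these cylinders are therefore locally constant on $\mathcal M$. By freeness there is only one such cylinder.

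Let $\sigma,\sigma'$ be the monodromies at the two poles, based along the arc. We conclude that $\langle\sigma,\sigma'\rangle$ is transitive, and that either $\sigma\sigma'$ is a $d$-cycle or both poles are smooth.

A $d$-cycle is an odd permutation. So the sign of the monodromy at a non-smooth pole differs from the sign at every other pole. Hence at most one pole is not smooth.

Choose a standard generating system of $\pi_1(Y\setminus B)$ beginning with four smooth poles, with monodromies $\sigma_1,\dots,\sigma_4$. Since $\sigma_1,\sigma_2$ are fixed-point-free involutions generating a transitive group, $\sigma_1\sigma_2$ has exactly two orbits, $O$ and $O'$. The involutions $\rho_j=(\sigma_1\sigma_2)^j\sigma_1$ send any given point of $O$ to all the points of $O'$.

The group $\langle\sigma_3,\sigma_4\rangle$ is transitive, so some $\sigma\in\{\sigma_3,\sigma_4\}$ sends some $x\in O$ into $O'$. Then $\sigma x=\rho_jx$ for some $j$.

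Braiding the first two poles shows that $(\rho_j,\sigma)$ is also the monodromy pair of a simple arc. So $\langle\rho_j,\sigma\rangle$ is transitive. It preserves $\{x,\sigma x\}$, and hence $d=2$. ∎

### 7.3. Conclusion

Let $g\ge5$. Hyperelliptic components are loci of covers, so Lemmas 7–10 leave two cases.

**Case 1: $\mathcal M$ is a full locus of double covers of a genus zero stratum.** A bad zero lies over an odd zero $y$ of the base that is not a branch value. Merge $y$ with a smooth pole $y'$ in a collision family of the base stratum.

The branch values stay distinct. So do the marked points of $X$, since at most one of them lies over $\{y,y'\}$, namely the other preimage of $y$. Its position is holomorphic in $\sqrt\varepsilon$. Thus the covers extend to a holomorphic map to $\mathcal T$ after taking this root. Proposition 5 now contradicts $\mathcal M\subset\mathcal C$.

**Case 2: $\mathcal M$ is a non-hyperelliptic stratum component.** By (Q8), there is a non-square differential of genus $g$ with a single zero. Using (D), split that zero into the labelled singular points of $\mathcal Q$. The complement of the diagonals is connected near this tuple, so we obtain a single component. In it, any zero can be merged with any other singular point, with a non-square limit and no other collision.

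This component is not hyperelliptic. Otherwise the original differential would be invariant under a hyperelliptic involution. Its zero would be a Weierstrass point $x$, so $(2g-2)x$ would be canonical and the differential would be a square.

Adding regular marked points does not change the set of components. So by (Q8), $\mathcal M$ is a relabelling of this component and has the same merging property. Corollary 6 contradicts $\mathcal M\subset\mathcal C$.

Thus no differential with a bad zero is Carathéodory when $g\ge5$. Together with §6 and Kra's theorem, this proves the Theorem. ∎

## 8. Where the method stops

Propositions 2, 3 and 5 hold in every genus, but they do not decide every case. Consider the genus four curves
$$y^5=x(x-1)(x-t),$$
with the pullback of $dx^2/(x(x-1)(x-t))$. These differentials have four zeros of order three and form a Teichmüller curve, so the zeros never collide. Each periodic direction has one cylinder, so the locus is free. Finally, (Q5) gives $\Lambda^-=4\cdot\frac9{40}+\frac1{10}=1$, which is consistent with Proposition 3. I do not know whether these differentials are Carathéodory.
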